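\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{geometry}
\usepackage{enumerate}
\usepackage[colorlinks=true,citecolor=teal,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\bx}{\mathbf x}
\newcommand{\be}{\mathbf e}
\newcommand{\dH}{d_{\HH}}
\newcommand{\GL}{\operatorname{GL}}

\begin{document}

\title[SBE classification of 3-manifold groups]{Sublinear biLipschitz classification of 3-manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the fundamental groups of closed 3-manifolds up to sublinear biLipschitz equivalence (SBE). Two irreducible non-geometric manifolds have SBE fundamental groups if and only if their decomposition graphs, with vertices coloured Seifert or hyperbolic, are bisimilar. The additive error can then be taken to be $O(r^{2/3})$. Thus the commensurability classes of the hyperbolic pieces, which are quasi-isometry invariants, are not seen by SBEs, and neither are the gluing maps. The main tool is a construction of SBEs between neutered hyperbolic spaces that induce prescribed linear maps on all the horospheres at once. As an application, bisimilar manifolds have homeomorphic $\kappa$-Morse boundaries as soon as $\kappa$ dominates $r^{2/3}$.
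\end{abstract}
\maketitle

\section{Introduction}

A sublinear biLipschitz equivalence, or SBE, is defined like a quasi-isometry, except that its additive error may grow sublinearly with the distance to a base-point. Cornulier introduced these maps to study the asymptotic cones of Lie groups \cite{Cor11}, and then raised the problem of classifying finitely generated groups up to SBE \cite{Cor19}. Since then several quasi-isometry invariants have been shown to be SBE invariants. These include the space of ends and the Gromov boundary \cite{Cor19}, the conformal dimension of certain boundaries \cite{Pal20a,Pal20b}, and the sublinearly Morse boundaries \cite{PQ}. A classification also requires a way to construct SBEs between groups that are not quasi-isometric, and the constructions in \cite{Cor11,Cor19} come from Lie theory.

In this paper we give a geometric construction, and use it to solve the classification problem for the fundamental groups of closed 3-manifolds. All manifolds are connected and orientable.

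\subsection{3-manifold groups up to quasi-isometry}
A closed irreducible 3-manifold $M$ which is not geometric splits canonically, along tori and Klein bottles, into Seifert and hyperbolic pieces. Its \emph{decomposition graph} has a vertex for each piece, coloured Seifert or hyperbolic, and an edge for each splitting surface. Two such graphs are \emph{bisimilar} if there is a nonempty relation between their vertices with the following property: related vertices have the same colour, and every neighbour of either one is related to a neighbour of the other. Behrstock and Neumann brought this notion into the subject and showed how to check it algorithmically \cite{BN08}.

Quasi-isometries preserve the decomposition, by Kapovich and Leeb \cite{KL97}. All closed non-geometric graph manifolds have quasi-isometric groups \cite{BN08}. Hyperbolic pieces, on the contrary, are rigid: by a theorem of Schwartz \cite{Sch95}, a quasi-isometry between two of them is close to a commensurability. For this reason the quasi-isometric classification, carried out for most manifolds in \cite{BN12}, involves the commensurability classes of the hyperbolic pieces and the way their cusps are glued. Coarser invariants have also been studied. See \cite{KL95,Sis11} for asymptotic cones, and \cite{Zbi} for Morse boundaries, which fall into nine homeomorphism types.

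\subsection{3-manifold groups up to sublinear biLipschitz equivalence}
We show that an SBE retains the combinatorics of the decomposition and nothing else.

\begin{introthm}[Theorems \ref{thm:glue} and \ref{thm:invariance}]\label{thm:A}
Let $M$ and $M'$ be closed, irreducible, non-geometric 3-manifolds. The following are equivalent.
\begin{enumerate}[\rm(1)]
\item $\pi_1M$ and $\pi_1M'$ are SBE.
\item $\pi_1M$ and $\pi_1M'$ are SBE with error $O(r^{2/3})$.
\item The decomposition graphs of $M$ and $M'$ are bisimilar.
\end{enumerate}
\end{introthm}

There are infinitely many such classes; consider a chain of Seifert pieces with one hyperbolic piece at its end. On the other hand, the manifolds glued from hyperbolic pieces alone form a single SBE class. This class contains the double of every cusped hyperbolic manifold, hence infinitely many quasi-isometry classes by \cite{KL97,Sch95}.

Adding the geometric manifolds and the connected sums completes the classification.

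\begin{introthm}[Section \ref{sec:sums}]\label{thm:B}
Two closed 3-manifolds have SBE fundamental groups if and only if one of the following holds.
\begin{enumerate}[\rm(1)]
\item Both are geometric and have the same geometry, where $\HH^2\times\RR$ and $\widetilde{\mathrm{SL}}_2(\RR)$ count as one.
\item Both are irreducible and non-geometric, and their decomposition graphs are bisimilar.
\item Both groups have infinitely many ends, and the aspherical prime summands of the two manifolds represent the same set of classes from {\rm(1)} and {\rm(2)}.
\end{enumerate}
In all cases there is an SBE with error $O(r^{2/3})$.
\end{introthm}

We make no claim that the exponent $2/3$ is optimal. The groups for which we build new equivalences contain $\ZZ^2$. Cornulier's question whether two word-hyperbolic groups can be SBE without being quasi-isometric \cite{Cor19} is therefore not settled here.

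\subsection*{Application}
Pallier and Qing proved that an SBE with error $\theta$ induces a homeomorphism of $\kappa$-Morse boundaries whenever $\kappa$ dominates $\theta$ \cite[Theorem A]{PQ}. They used this to tell groups apart. Together with Theorem \ref{thm:A} it can be used to identify boundaries. If $\kappa$ dominates $r^{2/3}$, then the homeomorphism type of $\partial_\kappa\pi_1M$ depends only on the bisimilarity class of the decomposition graph of $M$.

\subsection{Neutered spaces}
A hyperbolic piece of the universal cover is a neutered space, that is, $\HH^3$ with a family of disjoint horoballs removed. Most of the paper is devoted to the following statement. A marking consists of a colour and a linear coordinate system on each boundary horosphere (Definition \ref{def:marking}).

\begin{introthm}[Theorem \ref{thm:cusps}]\label{thm:C}
Between any two marked neutered spaces with the same set of colours there is an SBE with error $O(r^{2/3})$ that matches their horospheres bijectively and preserves colours. On every horosphere it is the identity in the given coordinates, up to the same error.
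\end{introthm}

Here is the idea. A geodesic passing a cusp at relative distance $1/\lambda$ spends time about $2\log\lambda$ in the horoball, whereas the detour in the neutered space has length about $\lambda$. We deform the plane at infinity by contracting such points towards the cusp by a factor $e^{-\lambda}$. This turns word length into hyperbolic depth. The cusps then become so sparse that any two families of them can be matched by a small biLipschitz perturbation.

The difficulty is that each contraction distorts shapes. Along a ray that makes many excursions of moderate size, the logarithm of the distortion would grow linearly. We therefore leave moderate excursions uncontracted and charge their length to a sublinear credit. While credit is being spent, we use the excursions to undo distortion. A potential function shows that these two effects balance.

\subsection{Organization of the paper}
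Section \ref{sec:prelim} fixes notation and states the results we quote. Section \ref{sec:stretch} constructs the deformation of the plane and bounds its distortion. Section \ref{sec:neutered} proves Theorem \ref{thm:C}. Sections \ref{sec:A} and \ref{sec:sums} prove Theorems \ref{thm:A} and \ref{thm:B}; from Sections \ref{sec:stretch} and \ref{sec:neutered} they use only the statement of Theorem \ref{thm:cusps}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}
Throughout, $\theta(t)=(1+|t|)^{2/3}$. The letter $C$ denotes a constant that may change from line to line. We write $A\lesssim B$ for $A\le CB$, and
\[A\asymp_e B\quad\text{for}\quad C^{-1}B-Ce\le A\le CB+Ce.\]
The \emph{eccentricity} of $A\in\GL_2(\RR)$ is $E(A)=\log(\|A\|\,\|A^{-1}\|)$. It satisfies $E(AB)\le E(A)+E(B)$. We use the upper half-space model of $\HH^3$, in which
\begin{equation}\label{eq:dH}
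\dH\big((x,s),(y,t)\big)=2\log\frac{|x-y|+s+t}{\sqrt{st}}+O(1).
\end{equation}

\subsection{Sublinear biLipschitz equivalence}
In a pointed metric space, $\|x\|$ is the distance from $x$ to the base-point. Let $\kappa\ge1$ be concave, nondecreasing and sublinear. A map $f\colon X\to X'$ is a \emph{$\kappa$-SBE} if
\[d(fx,fy)\asymp_{\kappa(\|x\|+\|y\|)}d(x,y)\quad\text{and}\quad d(x',fX)\lesssim\kappa(\|x'\|)\]
for all $x,y\in X$ and $x'\in X'$. An SBE is a $\kappa$-SBE for some $\kappa$. By \cite[Proposition 2.4]{Cor19}, $f$ is a $\kappa$-SBE if and only if there is $\bar f\colon X'\to X$ such that
\begin{equation}\label{eq:criterion}
d(fx,fy)\lesssim d(x,y)+\kappa(\|x\|+\|y\|),\qquad d(\bar ffx,x)\lesssim\kappa(\|x\|),
\end{equation}
and the same holds with $f$ and $\bar f$ exchanged. An SBE induces biLipschitz homeomorphisms between asymptotic cones with fixed base-points \cite{Cor11}.

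\subsection{Neutered spaces}\label{sec:neutprelim}
Let $\Gamma$ be a torsion-free non-uniform lattice in $\mathrm{PSL}_2(\mathbb C)$ having $\infty$ as a parabolic point. Remove from $\HH^3$ an invariant family of open horoballs with disjoint closures, one at each parabolic point, the one at $\infty$ being $\{t>1\}$. What remains is the \emph{neutered space} $\Omega$, with its path metric $d$.

Let $P\subset\RR^2$ be the set of finite parabolic points, which we call \emph{cusps}. Let $F_a$ be the horosphere at $a\in P\cup\{\infty\}$, and put $n(x)=d(x,F_\infty)$. For $p\in P$, let $h_p\le1$ be the Euclidean diameter of $F_p$ and let $o_p=(p,h_p)$ be its top. Disjointness gives
\begin{equation}\label{eq:disjoint}
|p-q|^2\ge h_ph_q\qquad(p\ne q).
\end{equation}
Put
\[\pi_a(\xi)=h_a\frac{\xi-a}{|\xi-a|^2},\qquad\pi_a(a)=0,\qquad\pi_\infty(\xi)=\xi.\]
We identify $F_a$ isometrically with $\RR^2$ so that $\pi_a(\xi)$ is the projection to $F_a$ of the ideal point $\xi\neq a$. We also write $\pi_a$ for the nearest point projection $\Omega\to F_a$. Then $\pi_a(o_p)=\pi_a(p)+O(1)$, and $\pi_a(F_b)$ has diameter at most $1$ for $b\ne a$.

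Let $[s]_T=s$ if $s\ge T$, and $[s]_T=0$ otherwise. For every large $T$, the distance formula for relatively hyperbolic spaces \cite{Sis13} gives
\begin{equation}\label{eq:formula}
d(x,y)\asymp_1\dH(x,y)+\sum_{a\in P\cup\{\infty\}}\big[\,|\pi_a(x)-\pi_a(y)|\,\big]_T.
\end{equation}
(The formula is usually stated with the coned-off distance. Up to constants, $\dH$ lies between that distance and $d$.)

\begin{definition}\label{def:marking}
A \emph{marking} of $\Omega$ consists of:
\begin{itemize}
\item a $\Gamma$-invariant map from $P\cup\{\infty\}$ onto a finite set of colours;
\item a matrix $m_\infty\in\GL_2^+(\RR)$ such that the translations by $\Lambda=m_\infty^{-1}\ZZ^2$ belong to $\Gamma$;
\item a $\Lambda$-invariant family $(m_p)_{p\in P}$ contained in a compact subset of $\GL_2^+(\RR)$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:net}
Every point of $\Omega$ is at uniformly bounded distance from a top $o_p$ with $p$ of any prescribed colour.
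\end{lemma}
\begin{proof}
By cocompactness, $x=(\xi,t)$ is at bounded distance from two horospheres $F_a,F_b\ne F_\infty$ of that colour, say with $h_b\le h_a$. Then $t\lesssim h_b$, $|a-\xi|^2\lesssim h_at$ and $|b-\xi|^2\lesssim h_bt$. By \eqref{eq:disjoint}, $h_b\lesssim t$. So $o_b$ is at bounded distance from $x$.
\end{proof}

\subsection{The geometric decomposition}\label{sec:JSJ}
Let $M$ be closed, irreducible and non-geometric. Its universal cover $X$ is cut by \emph{planes} into \emph{pieces}. The dual tree $T(M)$ has its vertices coloured Seifert or hyperbolic. Two decomposition graphs are bisimilar exactly when these coloured trees are isomorphic \cite[\S3--4]{BN08}.

Passing to a finite cover changes neither $X$ nor $T(M)$. We may therefore assume that all splitting surfaces are tori and that each Seifert piece of $M$ is a product $\Sigma\times S^1$ with $\chi(\Sigma)<0$; see \cite{AFW15}. We may also assume that $M$ is nonpositively curved, with flat totally geodesic splitting tori. Such a metric exists if there is a hyperbolic piece \cite{Lee95}. A graph manifold can be replaced by a nonpositively curved one with quasi-isometric group \cite{KL98}.

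By a \emph{wall} of $X$ we mean either a Seifert piece or a plane lying between two hyperbolic pieces. We quote two results.

\begin{theorem}[Kapovich--Leeb {\cite[\S3]{KL97}}]\label{thm:KL}
Let $X,X'$ be as above. A biLipschitz homeomorphism between asymptotic cones of $X$ and $X'$ maps each ultralimit of walls onto an ultralimit of walls of the same kind.
\end{theorem}

\begin{theorem}[Cashen--Martin {\cite[\S8.1]{CM17}}, after {\cite[\S1]{BN08}}]\label{thm:CM}
Let $\Sigma,\Sigma'$ be compact hyperbolic surfaces with geodesic boundary, whose boundary components are coloured surjectively by the same finite set. Let $\alpha$ be an isometry between boundary lines of $\widetilde\Sigma$ and $\widetilde\Sigma'$ of the same colour. Then there is a quasi-isometry $\widetilde\Sigma\to\widetilde\Sigma'$ that induces a colour-preserving bijection of the boundary lines and is uniformly close to an isometry on each of them, this isometry being $\alpha$ on the given line. The constants do not depend on $\alpha$.
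\end{theorem}

\section{Contracting the plane towards the cusps}\label{sec:stretch}

Fix a marked neutered space $\Omega$ and a small $\delta>0$. In this section constants do not depend on $\delta$ unless indicated.

\subsection{A forest of discs}
For $p\in P$ let $\rho_p=\delta h_p$. Let $D_p$ be the closed disc of radius $\rho_p$ about $p$, and let $D_p^*=1000D_p$ be its concentric dilate. Put $v_p=\delta\pi_p$ and $\lambda_p=|v_p|$, so that $\lambda_p(\xi)=\rho_p/|\xi-p|$ for $\xi\ne p$. Then \eqref{eq:disjoint} reads
\begin{equation}\label{eq:small}
\rho_q\le\delta^2\rho_a/\lambda_a(q)^2\qquad(a\ne q).
\end{equation}
In particular $D_a$ contains no other cusp $q$ with $\rho_q\ge\rho_a$. Since $\|Dv_a\|=\lambda_a^2/\rho_a$, we also get, for $a\neq q$,
\begin{equation}\label{eq:nested}
\rho_q\le\rho_a,\ D_q^*\cap D_a^*\ne\emptyset\quad\Longrightarrow\quad\rho_q\le C\delta^2\rho_a\ \text{ and }\ \operatorname{diam}v_a(D_q^*)\le C\delta^2.
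\end{equation}

Consider the discs $D_a$ with $\rho_a>\rho_q$ that meet $D_q^*$. If there is none, $q$ is a \emph{root}. Otherwise, by \eqref{eq:nested}, there is a unique smallest one $D_p$, and we call $p$ the \emph{parent} of $q$. Then $D_q^*\subset2D_p\setminus\{p\}$. By induction, every disc larger than $D_q$ that meets $D_q^*$ belongs to an ancestor of $q$.

Set $n_q=\log(1/\rho_q)$ if $q$ is a root, and
\[n_q=n_p+\log(\rho_p/\rho_q)+\lambda_p(q)\]
if $q$ has parent $p$. Thus $n_q\ge n_p+1$. By \eqref{eq:formula} and \eqref{eq:nested}, $n_q\asymp_1n(o_q)$, with constants depending on $\delta$.

\subsection{The model map}
Fix a smooth convex function $\omega$ with $\omega(\lambda)=0$ for $\lambda\le1$ and $\omega(\lambda)=\lambda-2$ for $\lambda\ge3$. For each $H\ge0$ fix a smooth function $\eta_H$ on $[0,\infty)$ with $\eta_H(0)=0$, $0\le\eta_H'\le1$ and $|\eta_H''|\le C$, such that $\eta_H(y)=y$ for $y\le H-1$ and $\eta_H(y)=H$ for $y\ge H+1$.

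The model depends on a \emph{credit} $J\ge100$, a number $H\ge0$, and an orthogonal reflection $S$ of $\RR^2$. Define functions $y\ge0$, $\tau$ and $c$ of $\lambda$ by
\begin{equation}\label{eq:profile}
\tfrac12y^2+J(1-e^{-y})=\omega(\lambda),\qquad\tau=\tfrac12y^2,\qquad c=\eta_H(y).
\end{equation}
Note that $\lambda-J-2\le\tau\le\lambda$. Put $G(0)=0$ and
\[G(z)=e^{-\tau}e^{-cS}z,\qquad\text{where }\lambda=1/|z|.\]
So an excursion of length $\lambda$ is split into a part $\tau$, paid for by contraction, and a part $J(1-e^{-y})$, taken on credit. The factor $e^{-cS}$ will remove eccentricity.

\begin{lemma}\label{lem:model}
The derivatives $y',\tau',c'$ lie in $[0,1]$, and $y'\le e^y/J$. The map $G$ is a homeomorphism supported in the unit disc. Away from $0$ we have $DG=e^{-\tau}e^{-cS}N$, where $\frac13\le\det N\le Ce^{2y}$,
\begin{equation}\label{eq:EN}
E(N)\le1.7\,y+7/J,
\end{equation}
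and
\begin{equation}\label{eq:N}
\|N^{\pm1}\|\lesssim\min\big(e^{2y},\,2+\lambda\big),\qquad\|DN\|\lesssim\lambda^2\min\big(e^{3y}/J,\,(2+\lambda)^2\big).
\end{equation}
\end{lemma}

What matters in \eqref{eq:EN} is that $1.7<2$, because $e^{-yS}$ can lower an eccentricity by $2y$.

\begin{proof}
Let $\mu=y+Je^{-y}\ge1$. Then $y'=\omega'/\mu$, which gives the first sentence. Since $\lambda\omega'\le\omega+2$,
\begin{equation}\label{eq:ydot}
\lambda y'\le\frac{y^2/2+J(1-e^{-y})+2}{y+Je^{-y}}\le e^y-1+\frac{2e^y}J.
\end{equation}
Also $|y''|\le\omega''/\mu+y'^2$, so that $\lambda|y''|\lesssim\min(e^{2y}/J,\,1+\lambda)$.

With $\be=z/|z|$, differentiation gives $N=I+\lambda(\tau'I+c'S)\,\be\,\be^{\top}$. Put $k_\pm=1+\lambda\tau'\pm\lambda c'$. We have $\tau'=yy'$ and $c'\le y'$. Using \eqref{eq:ydot} and $1+\min(y,y^2)\le2^y$,
\[k_+\le1+(1+y)\lambda y'\le e^y\Big(1+y(1-e^{-y})+\frac{2(1+y)}J\Big)\le(2e)^y\Big(1+\frac3J\Big).\]
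If $y\ge1$ then $k_-\ge1$. If $y\le1$ then, because $(1-y)e^y\le1$,
\[k_-\ge1-(1-y)\lambda y'\ge e^{-y}-2/J\ge\max\big(\tfrac13,\,e^{-y-7/J}\big).\]

In complex notation $Nw=(1+\gamma/2)w+(\gamma\be^2/2)\bar w$, where $1+\gamma$ lies on the circle with diameter $[k_-,k_+]$. Hence $\det N=1+\operatorname{Re}\gamma\in[k_-,k_+]$, and $E(N)$ is the distance from $1$ to $1+\gamma$ in the hyperbolic metric of the right half-plane. The circle is a hyperbolic circle centred on the real axis. Therefore $E(N)\le\max(\log k_+,-\log k_-)$, which gives \eqref{eq:EN}.

The bounds \eqref{eq:N} follow from those on $y'$ and $y''$, since $\|D\lambda\|=\lambda^2$ and $\|D\be\|=\lambda$. Finally, $G$ is a proper local diffeomorphism of $\RR^2\setminus\{0\}$ and is the identity near infinity, so it is a homeomorphism.
\end{proof}

\subsection{The construction}
We define a homeomorphism $g_p$ supported in $D_p$ for each $p\in P$. We proceed $\Lambda$-equivariantly, in order of decreasing radius. Modulo $\Lambda$ only finitely many radii exceed a given positive number, and discs of equal radius are disjoint.

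Let $\varphi_p=m_\infty\circ g_{a_1}\circ g_{a_2}\circ\cdots$ be the composition over all $a$ with $\rho_a>\rho_p$, the smaller discs acting first. Near $D_q^*$ we have $\varphi_q=m_\infty$ if $q$ is a root, and
\begin{equation}\label{eq:rec}
\varphi_q=\varphi_p\circ g_p
\end{equation}
if $q$ has parent $p$. Each $g_p$ will be a diffeomorphism away from its fixed point $p$, so $\varphi_q$ is smooth on $D_q^*$.

To define $g_p$, take the polar decomposition
\begin{equation}\label{eq:polar}
D\varphi_p(p)=\rho_p^{-1}e^{-u_p}\,U_p\,e^{H_pS_p}.
\end{equation}
Here $u_p\in\RR$, $U_p$ is a rotation, $S_p$ is a reflection and $H_p\ge0$. Let $G_p$ be the model map with parameters $J_p,H_p,S_p$, where $J_p$ is given by \eqref{eq:credit} below. Put $R_p=J_p+2+(H_p+1)^2$, so that $y\ge H_p+1$ when $\lambda\ge R_p$.

Choose a diffeomorphism $V_p$ of $\RR^2$ such that
\[V_p(v)=v\ \text{ for }|v|\le R_p,\qquad V_p(v)=U_p^{-1}m_pv\ \text{ for }|v|\ge CR_p,\]
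with $\|DV_p^{\pm1}\|\le C$ and $\|D^2V_p(v)\|\le C/|v|$. To obtain it, follow a path in $\GL_2^+(\RR)$ slowly as a function of $\log|v|$. Now set
\[w_p=V_p\circ v_p,\qquad g_p(\xi)=p+\rho_p\,G_p\big(w_p(\xi)/|w_p(\xi)|^2\big),\qquad g_p(p)=p.\]
When we discuss $g_p$ at a point $\xi$, the functions $y,\tau,c$ are evaluated at $|w_p(\xi)|$. By \eqref{eq:nested}, if $q$ is a child of $p$, then each of $w_p,y,\tau,c$ varies by at most $1$ on $D_q^*$.

It remains to define the credits. For a child $q$ of $p$, let $y_q$ be the minimum of $y$ on $D_q^*$. Put
\begin{equation}\label{eq:credit}
J_q=100\,n_q^{2/3}\ \text{ for a root},\qquad J_q=\min\big(100\,n_q^{2/3},\ J_pe^{-y_q}+100\big)\ \text{ otherwise}.
\end{equation}

\subsection{The eccentricity is sublinear}
Let $E_q$ be the maximum of $E(D\varphi_q)$ on $D_q^*$; thus $2H_q\le E_q$. Let $\nu_q$ be the least number such that
\[\|D\varphi_q(\xi)^{-1}D\varphi_q(\zeta)-I\|\le\nu_q|\xi-\zeta|/\rho_q\qquad(\xi,\zeta\in D_q^*).\]

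\begin{proposition}\label{prop:ecc}
If $\delta$ is small enough, then $\nu_q\le n_q^{C}$ and $E_q\le C_\delta\,n_q^{1/3}$ for all $q\in P$.
\end{proposition}

\begin{proof}
For a root, $\nu_q=0$ and $E_q=E(m_\infty)$. Let $q$ have parent $p$. We abbreviate $J=J_p$, $H=H_p$, $S=S_p$ and $\lambda=\lambda_p(q)$, and we put
\[\nu^*=\nu_p\,e^{9y_q-y_q^2/2}\lesssim\nu_p.\]
Call the step from $p$ to $q$ \emph{ordinary} if $y\le H-1$ throughout $D_q^*$. In that case $c=y$ and $w_p=v_p$ on $D_q^*$. In general $Dg_p=e^{-\tau}e^{-cS}\tilde N$, where $\tilde N$ is $N$ multiplied by the derivative of a uniformly biLipschitz map coming from $V_p$. In an ordinary step $\tilde N=N$.

\smallskip\noindent\emph{Step 1: the recursion for $\nu$.}
Let $\xi,\zeta\in D_q^*$ and $Q=D\varphi_p(g_p\xi)^{-1}D\varphi_p(g_p\zeta)$. By \eqref{eq:rec},
\[D\varphi_q(\xi)^{-1}D\varphi_q(\zeta)-I=Dg_p(\xi)^{-1}(Q-I)Dg_p(\zeta)+\big(Dg_p(\xi)^{-1}Dg_p(\zeta)-I\big).\]
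Lemma \ref{lem:model} gives $\|Dg_p^{\pm1}\|\lesssim e^{3y\mp\tau}$. So the first term has norm $\lesssim\nu^*|\xi-\zeta|/\rho_p$. By the same lemma, the second has norm $\lesssim K\lambda^2|\xi-\zeta|/\rho_p$, where we may take $K=(2+\lambda)^C$ in all cases and $K=e^{6y_q}/J$ in an ordinary step. Since $\lambda\ge\frac12$, \eqref{eq:small} yields
\begin{equation}\label{eq:nu}
\nu_q\le C\delta^2(\nu^*+K).
\end{equation}
As $2+\lambda\le n_q$, induction gives $\nu_q\le n_q^C$ for small $\delta$.

\smallskip\noindent\emph{Step 2: the recursion for $E$.}
Let $A=D\varphi_p(p)$, and now let $Q=A^{-1}D\varphi_p(g_p\xi)$. Then
\[D\varphi_q(\xi)=e^{-\tau}\,(Ae^{-cS})\,(e^{cS}Qe^{-cS})\,\tilde N.\]
We have $|g_p\xi-p|\lesssim\rho_pe^{c-\tau}$, so $\|e^{cS}Q^{\pm1}e^{-cS}-I\|\lesssim\nu_pe^{3c-\tau}\lesssim\nu^*$. With \eqref{eq:polar} this gives
\begin{equation}\label{eq:E1}
E(D\varphi_q(\xi))\le2(H-c)+2\log(1+C\nu^*)+E(\tilde N).
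\end{equation}
If the step is not ordinary, then $c\ge H-2$ on $D_q^*$. Hence \eqref{eq:E1} and \eqref{eq:N} give
\begin{equation}\label{eq:reset}
E_q\le C\log n_q.
\end{equation}
If it is ordinary, then \eqref{eq:E1} and \eqref{eq:EN} give $E_q\le E_p-0.3y_q+7/J+C\nu^*$. Subadditivity of $E$ alone gives $E_q\le E_p+3.7(y_q+1)+7/J$. Thus
\begin{equation}\label{eq:E2}
E_q\le E_p-0.3\,y_q+7/J+\min(C\nu^*,\,4y_q+4).
\end{equation}

\smallskip\noindent\emph{Step 3: absorbing the last term.}
Let $\Psi(\nu)=\frac1{60}\log(1+\nu/\delta)$. In an ordinary step, for small $\delta$, \eqref{eq:nu} gives $1+\nu_q/\delta\le(1+\nu^*)e^{6y_q}(1+1/J)$. Therefore
\begin{equation}\label{eq:Psi}
\Psi(\nu_q)\le\tfrac1{60}\log(1+\nu^*)+0.1\,y_q+1/J.
\end{equation}
We claim that, for small $\delta$,
\begin{equation}\label{eq:absorb}
\min(C\nu^*,\,4y_q+4)\le\Psi(\nu_p)-\tfrac1{60}\log(1+\nu^*).
\end{equation}
Put $Z=e^{y_q^2/2-9y_q}/\delta\ge e^{-41}/\delta$. The right side of \eqref{eq:absorb} equals $\frac1{60}\log\frac{1+Z\nu^*}{1+\nu^*}$. If $\nu^*\ge1$, this is at least $\frac1{60}\log(Z/2)$, which exceeds $4y_q+4$ for every value of $y_q$ once $\delta$ is small. If $\nu^*\le1$, then by concavity it is at least $\frac{\nu^*}{60}(\log Z-1)$, which exceeds $C\nu^*$ once $\delta$ is small. This proves the claim.

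Adding \eqref{eq:E2}, \eqref{eq:Psi} and \eqref{eq:absorb}, we find that in an ordinary step
\begin{equation}\label{eq:net}
E_q+\Psi(\nu_q)\le E_p+\Psi(\nu_p)-y_q/5+8/J.
\end{equation}

\smallskip\noindent\emph{Step 4: the potential.}
Let $\Phi_q=E_q+\Psi(\nu_q)-\frac15\log J_q$, and consider an ordinary step. If $J_q=Je^{-y_q}+100$, then, since $J\geq100$,
\[\tfrac15\log(J_q/J)\ge-y_q/5+\tfrac15\log(1+100/J)\ge-y_q/5+8/J.\]
By \eqref{eq:net}, $\Phi_q\le\Phi_p$. Otherwise $J_q=100n_q^{2/3}$ and $J\le J_q\le2J$, so $\Phi_q\le\Phi_p+8/J\le\Phi_p+n_q^{-2/3}$.

At a root we have $\Phi_q\le C_\delta\log n_q$. By \eqref{eq:reset} the same holds after a step that is not ordinary. Since $n$ increases by at least $1$ at each step,
\[\Phi_q\le C_\delta\log n_q+\sum_{1\le k\le n_q}k^{-2/3}\]
for every $q$. The bound on $E_q$ follows.
\end{proof}

\section{SBE between neutered spaces}\label{sec:neutered}

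From now on $\delta$ is fixed and constants may depend on it. Write $\theta_p=\theta(n_p)$. By Proposition \ref{prop:ecc}, the numbers $J_p$, $H_p^2$ and $R_p$ are $O(\theta_p)$.

\subsection{Reading the metric in the deformed plane}
Put $x_p=\varphi_p(p)$ and $\bx_p=(x_p,e^{-u_p})\in\HH^3$. For $a\ne p$ in $P$ put
\[z_a(p)=\Big(\log\frac1{|x_p-x_a|}-u_a\Big)_+\frac{x_p-x_a}{|x_p-x_a|}.\]
The next proposition shows that the points $x_p$ and their \emph{weights} $u_p$ determine the marked space up to errors $O(\theta)$.

\begin{proposition}\label{prop:read}
The points $x_p$ are distinct, and the following hold.
\begin{enumerate}[\rm(i)]
\item $u_p\asymp_1n_p$.
\item $d(o_p,o_q)\asymp_{\theta_p+\theta_q}\dH(\bx_p,\bx_q)+\sup_{b\in P\cup\{\infty\}}|\pi_b(p)-\pi_b(q)|$.
\item $z_a(p)=\delta m_a\pi_a(p)+O(\theta_a+\theta_p)$.
\item If $a\in P$ and $d(o_p,F_a)=O(1)$, then $\bx_p$ is at distance $O(\theta_p)$ from $\big(x_a,e^{-u_a-|\delta m_a\pi_a(p)|}\big)$.
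\item There is $C_0$ such that for large $t$, the points $x_p$ of weight at most $t$ are at least $e^{-t-C_0\theta(t)}$ apart, and every disc of radius $e^{-t}$ contains a point $x_p$ of each colour with weight in $(t,t+C_0\theta(t)]$.
\end{enumerate}
\end{proposition}

\begin{proof}
We start with three observations.

\smallskip
(a) By Proposition \ref{prop:ecc}, both singular values of $D\varphi_a$ on $D_a^*$ are $\rho_a^{-1}e^{-u_a+O(\theta_a)}$. Since $\varphi_a$ is a homeomorphism, it multiplies distances in $\frac12D_a^*$ by a factor of the same form.

\smallskip
(b) Let $\xi\ne\zeta$ lie in $\frac12D_a^*\setminus\{a\}$, and let $\ell=\min(|w_a(\xi)|,|w_a(\zeta)|)$. Then
\begin{equation}\label{eq:twopoint}
\log\frac1{|\varphi_ag_a\xi-\varphi_ag_a\zeta|}=u_a+\log\frac{\rho_a}{|\xi-\zeta|}+\ell+O(\theta(n_a+\ell)).
\end{equation}
Indeed, $V_a$ contributes a bounded factor. The map $G_a$ is the radial map $z\mapsto e^{-\tau}z$, followed by a map with derivative $e^{-cS}(I+kS\be\be^\top)$, where $k=\lambda c'/(1+\lambda\tau')$. We have $k\le1/y$, and $1-k=k_-/(1+\lambda\tau')\ge1/C$ when $y\le2$. So the second map is $Ce^{H_a}$-biLipschitz. The radial map multiplies the distance in question by a factor between $\frac12e^{-\tau(\ell)}$ and $\sup_{\lambda\ge\ell}(1+\lambda)e^{-\tau(\lambda)}$. Now use $\tau(\lambda)=\lambda+O(\theta_a)$ and (a).

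\smallskip
(c) Given $s>0$, apply to $p$ all the maps $g_b$ with $\rho_b<s$, smallest first, and call the result $p^*$. The remaining maps, followed by $m_\infty$, send $p^*$ to $x_p$. If $\rho_p\ge s$ then $p^*=p$. Otherwise only ancestors of $p$ act, and $p,p^*\in2D_b$, where $b$ is the largest among $p$ and its ancestors with $\rho_b<s$.

\smallskip\noindent\emph{Proof of {\rm(i)} and {\rm(ii)}.}
Let $p\ne q$ and $r=|p-q|+\rho_p+\rho_q$. Let $\Delta$ be the disc of radius $2r$ about $p$. Call a cusp $b$ \emph{small} if $\rho_b<r/100$, and \emph{large} otherwise. Let $a$ be the smallest large cusp whose disc meets $\Delta$. Then $\Delta\subset\frac12D_a^*$, and on $\Delta$ the composition of $m_\infty$ with the maps of all the large cusps is $\varphi_ag_a$. If there is no such $a$, this composition is $m_\infty$; in that case read $u_a=0$, $\rho_a=1$ and $w_a=\pi_a=0$ below.

Recall that $w_a(a)=0$. Put $\ell=\min(|w_a(p)|,|w_a(q)|)$ and
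\[t=u_a+\log\frac{\rho_a}r+\ell,\qquad\sigma_p=\log\frac r{\rho_p}+\sum_{b\text{ small ancestor of }p}\lambda_b(p).\]
We claim that
\begin{equation}\label{eq:branch}
u_p-t-\big(|w_a(p)|-\ell\big)\asymp_{\theta_p}\sigma_p,
\end{equation}
and likewise for $q$. If $p$ is large, then $a=p$ by \eqref{eq:nested}, and both sides are bounded.

Suppose that $p$ is small. By \eqref{eq:nested}, an ancestor $b$ of $a$ with $\lambda_b(a)\ge2$ is an ancestor of $p$, and $\lambda_b(p)=\lambda_b(a)+O(1)$. Hence $n_a+|w_a(p)|\lesssim n_p$. Apply the chain rule to $u_p=\log(1/\rho_p)-\frac12\log\det D\varphi_p(p)$. Using (a), (c) and Lemma \ref{lem:model}, we get
\[u_p=u_a+\log\frac{\rho_a}{\rho_p}+|w_a(p)|-\frac12\sum_b\log\det Dg_b+O(\theta_p).\]
The sum is over the small ancestors $b$ of $p$. If $\hat b$ is the child of $b$ in the direction of $p$, then $Dg_b$ is evaluated at a point of $D^*_{\hat b}$. Let $\tau_b$ be the value of $\tau$ there.

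The term $-\frac12\log\det Dg_b$ lies between $\tau_b/2-C$ and $\tau_b+C$, with $C$ independent of $\delta$. Also $\log(\rho_b/\rho_{\hat b})\ge\log(1/4\delta^2)$, and we may assume that $\delta$ was chosen so that this exceeds $2C$. So the left side of \eqref{eq:branch} is $\asymp_{\theta_p}\log(r/\rho_p)+\sum_b\tau_b$. By \eqref{eq:profile} and \eqref{eq:credit},
\[\tau_b-1\le|w_b(p)|\le\tau_b+(J_b-J_{\hat b})+C.\]
The differences of credits telescope to $O(\theta_p)$. The number of terms is at most $\log(r/\rho_p)$, and $|w_b|$ is comparable to $\lambda_b$. This proves \eqref{eq:branch}. The same computation with $r=100$, when all cusps are small, gives $u_p\asymp_{\theta_p}n_p$, hence (i).

Next we have
\begin{equation}\label{eq:modeldist}
\dH(\bx_p,\bx_q)=u_p+u_q-2t+O(\theta_p+\theta_q).
\end{equation}
Indeed, by \eqref{eq:branch}, $t\le u_p,u_q$ up to this error. If $p$ and $q$ are both small, then (c) with $s=r/100$ gives $0.9r\le|p^*-q^*|\le1.1r$. Moreover $w_a(p^*)=w_a(p)+O(1)$, and similarly for $q$. So \eqref{eq:twopoint} gives $\log(1/|x_p-x_q|)=t+O(\theta_p+\theta_q)$. If instead $p$ is large, then $t=u_p+O(1)$ and $|x_p-x_q|\le e^{-u_p+O(\theta_p)}$ by (a). In both cases \eqref{eq:dH} gives \eqref{eq:modeldist}.

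Now apply \eqref{eq:formula} to $o_p$ and $o_q$, with $T$ much larger than $1/\delta$. We have $\dH(o_p,o_q)=\log(r/\rho_p)+\log(r/\rho_q)+O(1)$. A cusp $b$ contributes only if $D_b$ contains $p$ or $q$. A large $b\ne a$ contributes nothing, because $\pi_b$ is almost constant on $D_a^*$ by \eqref{eq:nested}. A small disc contains at most one of $p$ and $q$. Therefore
\[d(o_p,o_q)\asymp_1\sigma_p+\sigma_q+|\pi_a(p)-\pi_a(q)|+|p-q|.\]
Compare this with \eqref{eq:branch} and \eqref{eq:modeldist}. We have $|w_a(p)|+|w_a(q)|-2\ell\lesssim|\pi_a(p)-\pi_a(q)|$, and $|\pi_b(p)-\pi_b(q)|\lesssim d(o_p,o_q)+1$ for all $b$. So (ii) follows.

\smallskip\noindent\emph{Proof of {\rm(iii)}.}
Now let $a\ne p$ be arbitrary, and take $p^*$ from (c) with $s=\rho_a$. If $a$ is not an ancestor of $p$, then neither $p$ nor $p^*$ lies in $D_a$. So $\pi_a(p)$ is bounded and $x_p\notin\varphi_a(D_a)$. By (a),
\begin{equation}\label{eq:sep}
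|x_p-x_a|\ge e^{-u_a-C\theta_a},
\end{equation}
and (iii) holds.

If $a$ is an ancestor of $p$, let $w=w_a(p^*)=w_a(p)+O(1)$. By the definition of $V_a$ and by (a),
\begin{equation}\label{eq:radial}
U_aw=\delta m_a\pi_a(p)+O(\theta_a),\qquad\log\frac1{|x_p-x_a|}=u_a+|w|+O(\theta_p).
\end{equation}
This suffices when $|w|\le C_1\theta_a$, for any fixed $C_1$. If $|w|>C_1\theta_a$ and $C_1$ is large, then $c=H_a$. Integrating $D\varphi_a$ from $a$ to $g_ap^*$ and using \eqref{eq:polar},
\[x_p-x_a=e^{-u_a-\tau}\,U_a\big(I+O(\nu_ae^{3H_a-\tau})\big)\frac w{|w|^2}.\]
The error term is $O(1/|w|)$. So $x_p-x_a$ makes an angle $O(1/|w|)$ with $U_aw$, and (iii) follows from \eqref{eq:radial}.

\smallskip\noindent\emph{Proof of {\rm(iv)}.}
If $\lambda_a(p)\le2$, then $d(o_p,o_a)$ is bounded and we use (ii). Otherwise $a$ is an ancestor of $p$, and \eqref{eq:branch} for the pair $(p,a)$ reads $u_p-u_a-|w_a(p)|\asymp_{\theta_p}\sigma_p$. Here $\sigma_p=O(\log n_p)$, because $\dH(o_p,o_a)=O(\log n_p)$ and $\pi_b(p)-\pi_b(a)$ is bounded for all $b\ne a$. Now use \eqref{eq:radial} and \eqref{eq:dH}.

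\smallskip\noindent\emph{Proof of {\rm(v)}.}
Of two distinct cusps, at least one is not an ancestor of the other. So \eqref{eq:sep} and (i) give the separation, and in particular the points $x_p$ are distinct.

The discs containing a given point belong to one line of descent, and $\operatorname{diam}\varphi_q(D_q)\lesssim e^{-n_q/C}$. Hence the compositions $m_\infty\circ g_{a_1}\circ g_{a_2}\circ\cdots$ converge uniformly. The limit is continuous and at bounded distance from $m_\infty$, so it is onto. It sends $q$ to $x_q$. Therefore the points $x_q$ of weight above any given bound are dense.

Take $q$ with $u_q$ much larger than $t$. Using Lemma \ref{lem:net}, follow a shortest path from $F_\infty$ to $o_q$, in unit steps and at bounded distance, by the tops of cusps $p_0,\dots,p_k=q$. Choose all but the last of the prescribed colour. By (i) and (ii), $u_{p_j}\asymp_1j$ and $\dH(\bx_{p_j},\bx_{p_{j+1}})\lesssim\theta(j)$. Let $i$ be the last index with $u_{p_i}\le t$. Then $t<u_{p_{i+1}}\le t+C\theta(t)$, and
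\[|x_{p_{i+1}}-x_q|\le\sum_{j>i}e^{-u_{p_j}+C\theta(j)}\le e^{-t+C\theta(t)}.\]
Applying this with $t+C_2\theta(t)$ in place of $t$, for a large $C_2$, proves (v).
\end{proof}

\subsection{Matching the cusps}
The next lemma is a quantitative form of Cantor's back-and-forth argument.

\begin{lemma}\label{lem:match}
Consider two $\ZZ^2$-invariant sets of coloured and weighted points in $\RR^2$, with the same colours, both satisfying Proposition \ref{prop:read}{\rm(v)}. There is a biLipschitz homeomorphism $\psi$ of $\RR^2$, commuting with $\ZZ^2$, that maps the first set onto the second, preserves colours, and has the following property. If $x$ has weight $u$, then $\psi(x)$ has weight $u+O(\theta(u))$, and
\[|\psi(z)-\psi(x)-(z-x)|\lesssim e^{-s}/s\quad\text{whenever }|z-x|=e^{-s}\text{ with }s\ge u+C\theta(u).\]
\end{lemma}

\begin{proof}
Let $t_0$ be large. Define $\theta_k=\theta(t_k)$ and
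\[r_k=e^{-t_k-(C_0+1)\theta_k},\qquad s_k=r_ke^{-\theta_k},\qquad t_{k+1}=t_k+C_3\theta_k.\]
Choose $C_3$ so that every disc of radius $s_k/2$ contains points of both sets, of every colour, with weights in $(t_k,t_{k+1}]$. We have $\sum_k1/\theta_k\lesssim\int_{t_0}^\infty\theta^{-2}$, so we may assume $\sum_k2/\theta_k\le\frac12$.

We construct equivariant maps $\psi_k=\mathrm{id}+f_k$, with $f_0=0$ and $f_k$ being $\frac12$-Lipschitz. Before stage $k$, certain pairs $(x,x')$ have been matched. They satisfy $\psi_k(x)=x'$, and both weights are at most $t_k$.

If $k$ is even, then for each unmatched point $x$ of the first set with weight at most $t_k$, choose a partner $x'$ within $s_k/2$ of $\psi_k(x)$. If $k$ is odd, then for each unmatched point $x'$ of the second set with weight at most $t_k$, choose a partner $x$ within $s_k/2$ of $\psi_k^{-1}(x')$. Partners are chosen equivariantly, of the right colour, and with weight in $(t_k,t_{k+1}]$; in particular they are unmatched. In both cases $|\psi_k(x)-x'|\le s_k$. By separation, the discs $B(x,r_k)$ about the new points are disjoint, and they lie at distance at least $e^{\theta_k}r_k/4$ from the points matched earlier.

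On each such disc put $f_{k+1}=\chi f_k+(1-\chi)(x'-x)$. Here $\chi$ vanishes on $B(x,s_k)$ and increases to $1$ at radius $r_k$, linearly in $\log|z-x|$. Elsewhere put $f_{k+1}=f_k$. On the annulus we have $|\nabla\chi|=1/(\theta_k|z-x|)$ and $|f_k(z)-(x'-x)|\le2|z-x|$. So the Lipschitz constant grows by at most $2/\theta_k$, and $|f_{k+1}-f_k|\le2r_k$.

The limit $\psi$ is biLipschitz and matches the two sets. The two weights of a pair matched at stage $k\ge2$ lie in $(t_{k-2},t_{k+1}]$. Stages $0$ and $1$ involve only finitely many orbits. This gives the statement on weights. It also gives $s_k\ge e^{-u-C\theta(u)}$ if a point $x$ of weight $u$ is matched at stage $k$.

For such an $x$, let $|z-x|=e^{-s}\le s_k$. Then $\psi_{k+1}(z)-\psi_{k+1}(x)=z-x$. A later stage $l$ fixes the image of $x$. It moves the image of $z$ only if $e^{-s}\ge e^{\theta_l}r_l/4$. In that case $t_l\ge s/2$, and the displacement is at most $8e^{-\theta_l}e^{-s}$. These displacements sum to $O(e^{-s}/s)$.
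\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}

\begin{theorem}\label{thm:cusps}
Let $\Omega,\Omega'$ be marked neutered spaces with the same set of colours. There are a colour-preserving bijection $a\mapsto a'$ from $P$ to $P'$, extended by $\infty'=\infty$, and maps $f\colon\Omega\to\Omega'$ and $\bar f\colon\Omega'\to\Omega$, such that
\begin{equation}\label{eq:piece}
d(fx,fy)\lesssim d(x,y)+\theta(n(x)+n(y)),\qquad d(\bar ffx,x)\lesssim\theta(n(x)).
\end{equation}
Moreover, if $\alpha_a=(m'_{a'})^{-1}m_a\colon F_a\to F'_{a'}$, then
\begin{equation}\label{eq:boundary}
d(fx,\alpha_ax)\lesssim\theta(n(x))\qquad(a\in P\cup\{\infty\},\ x\in F_a).
\end{equation}
The same estimates hold with the two spaces exchanged.
\end{theorem}

\begin{proof}
Carry out the construction of Section \ref{sec:stretch} for both spaces, with the same $\delta$. Take $\psi$ from Lemma \ref{lem:match}, and define $p'$ by $\psi(x_p)=x_{p'}$. Below, (i)--(iv) refer to Proposition \ref{prop:read}. The lemma, (i) and \eqref{eq:dH} give $n_{p'}\asymp_1n_p$ and
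\[\dH(\bx_{p'},\bx_{q'})=\dH(\bx_p,\bx_q)+O(\theta_p+\theta_q),\qquad z_{a'}(p')=z_a(p)+O(\theta_a+\theta_p).\]
We deduce that
\begin{equation}\label{eq:proj}
\pi_{a'}(p')=\alpha_a\pi_a(p)+O(\theta_p)\qquad\text{for all }a\in P\cup\{\infty\}.
\end{equation}
Indeed, if $a$ is an ancestor of $p$, or $a'$ is an ancestor of $p'$, then $n_a\lesssim n_p$ and we use (iii). For any other $a\in P$, both projections are bounded. For $a=\infty$, use $x_p=m_\infty p+O(1)$ and $\psi=\mathrm{id}+O(1)$.

Now (ii) gives $d(o_{p'},o_{q'})\asymp_{\theta_p+\theta_q}d(o_p,o_q)$. For $x\in\Omega$, choose $o_p$ at bounded distance from $x$ and put $f(x)=o_{p'}$. Define $\bar f$ symmetrically. Then \eqref{eq:piece} holds.

Let $x\in F_a$, with $p$ as above. If $a=\infty$, then $n_{p'}$ is bounded, and \eqref{eq:boundary} follows from \eqref{eq:proj}. Otherwise choose $o_{q'}$ at bounded distance from $\alpha_ax$. By \eqref{eq:formula}, $n_a$ and $n_{q'}$ are $O(n_p)$. Applying (iv) in both spaces gives $\dH(\bx_{p'},\bx_{q'})\lesssim\theta_p$. By \eqref{eq:proj}, $\pi_{a'}(p')=\pi_{a'}(q')+O(\theta_p)$. For $b\ne a$, the following equalities hold up to $O(\theta_p)$:
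\[\pi_{b'}(p')=\alpha_b\pi_b(p)=\alpha_b\pi_b(a)=\pi_{b'}(a')=\pi_{b'}(q').\]
So (ii) gives $d(o_{p'},o_{q'})\lesssim\theta_p$, which is \eqref{eq:boundary}.
\end{proof}

\section{SBE and the geometric decomposition}\label{sec:A}

Let $M,M'$ be as in \S\ref{sec:JSJ}, with universal covers $X,X'$. In Theorem \ref{thm:A} it is clear that (2) implies (1). We prove the other two implications.

\subsection{Bisimilar manifolds are SBE}
We extend a map piece by piece, following the scheme of \cite{BN08}. The \emph{type} of a piece is the isomorphism class of the coloured tree rooted at that piece. There are finitely many types. We colour each boundary plane of a piece by the type of the piece on its other side. Two pieces of the same type then have the same set of colours.

On each splitting torus choose two independent homology classes, one assigned to each side, so that the class assigned to a Seifert side is its fibre. This is possible because the fibres of adjacent Seifert pieces are independent. These classes give two \emph{framing vectors} on every plane. An affine map between co-oriented planes of $X$ and $X'$ is \emph{admissible} if it sends each framing vector to the corresponding one, up to sign.

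\begin{lemma}\label{lem:extend}
Let $Z\subset X$ and $Z'\subset X'$ be pieces of the same type. Let $\alpha\colon F\to F'$ be an admissible map between boundary planes of the same colour. Then there are maps $f\colon Z\to Z'$ and $\bar f\colon Z'\to Z$, a colour-preserving bijection of the boundary planes, and admissible maps between corresponding planes, one of which is $\alpha$, such that \eqref{eq:piece} and \eqref{eq:boundary} hold in both directions with $n=d(\cdot,F)$. The constants depend only on $M$ and $M'$.
\end{lemma}

\begin{proof}
Suppose that $Z$ is hyperbolic. Identify $Z$ and $Z'$ with neutered spaces, by equivariant biLipschitz maps, so that $F$ and $F'$ are the horospheres at infinity. Let $m_\infty$ send the framing of $F$ to the standard basis, and let $m'_\infty=m_\infty(D\alpha)^{-1}$. After reflecting the coordinates of either space if necessary, both determinants are positive. For the other horospheres, let $m_p$ and $m'_{p}$ send the framing vectors, with suitable signs, to the standard basis.

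Theorem \ref{thm:cusps} now gives the lemma for the linear part of $\alpha$. Composing with a deck transformation stabilizing $F'$ accounts for the translation part, up to bounded error. Up to deck transformations only finitely many cases occur, so the constants are uniform.

Suppose that $Z=\widetilde\Sigma\times\RR$. Scale the fibre, and choose the boundary lengths of the hyperbolic surface $\Sigma$, so that the framing of each boundary plane $\ell\times\RR$ has the form $(0,1),(1,s_\ell)$. As in \cite{KL98}, we remove the slopes $s_\ell$ by a shear $(x,t)\mapsto(x,t-\beta(x))$.

To define $\beta$, retract $\widetilde\Sigma$ equivariantly to a tree with a base-point $o$. Distinct boundary lines overlap in this tree along segments of length less than some $L$. Let $\beta(x)$ be the sum, over the lines $\ell$ whose overlap with $[o,x]$ is longer than $L$, of $s_\ell$ times the signed length of that overlap, measured along $\ell$. Then $\beta$ is coarsely Lipschitz. On each line $\ell$ it is uniformly close to an affine function of slope $s_\ell$.

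After shearing $Z$ and $Z'$, the admissible maps are, up to bounded error, the products of two isometries of $\RR$. Extend the first factor of $\alpha$ by Theorem \ref{thm:CM}, and keep the second. The result is a uniform quasi-isometry with the required properties.
\end{proof}

\begin{theorem}\label{thm:glue}
If $T(M)$ and $T(M')$ are isomorphic as coloured trees, then $X$ and $X'$ are $\theta$-SBE.
\end{theorem}

\begin{proof}
Choose two planes that correspond under an isomorphism, and an admissible map between them. Put the base-points on these planes. Apply Lemma \ref{lem:extend} on both sides, and continue outwards. Every piece of $X$ is matched with exactly one piece of $X'$, and conversely. Call the plane through which a piece was reached its \emph{entry plane}. The maps of the pieces define $f\colon X\to X'$ and $\bar f\colon X'\to X$, with either choice on the planes. We check \eqref{eq:criterion}. Its second condition follows from \eqref{eq:piece} and \eqref{eq:boundary}, since $n(x)\le\|x\|$.

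Pieces are convex, so a geodesic $[x,y]$ is a union of segments $\gamma_i$ contained in successive pieces $Z_i$. Distinct planes are uniformly separated, so the number of segments is $O(d(x,y)+1)$. Let $N_i$ be the larger of the distances from the endpoints of $\gamma_i$ to the entry plane of $Z_i$. Use \eqref{eq:piece} on each segment, and \eqref{eq:boundary} on both sides of each plane that is crossed. This gives
\[d(fx,fy)\lesssim\sum_i\big(|\gamma_i|+\theta(N_i)\big).\]

The pieces $Z_i$ form a geodesic in the tree. So every $\gamma_i$, with at most one exception, has an endpoint on the entry plane of $Z_i$. For these, $N_i\le|\gamma_i|$ and $\theta(N_i)\le1+|\gamma_i|$. For the exception, $N_i\le\|x\|+\|y\|$. Hence $d(fx,fy)\lesssim d(x,y)+\theta(\|x\|+\|y\|)$. The same argument applies to $\bar f$.
\end{proof}

\subsection{SBE invariance of the coloured tree}

\begin{theorem}\label{thm:invariance}
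An SBE $f\colon X\to X'$ induces an isomorphism of coloured trees $T(M)\to T(M')$.
\end{theorem}

\begin{proof}
There is $\varepsilon>0$ such that for all large $r$:
\begin{itemize}
\item[$(*)$] if $W_1\ne W_2$ are walls and $x\in W_1$, then $W_1\cap B(x,r)$ contains a point at distance at least $\varepsilon r$ from $W_2$.
\end{itemize}
Indeed, if $W_1$ is a Seifert piece, then $W_2$ lies beyond one of its boundary planes, and we move away from that plane in the surface factor. If $W_1$ is a plane, then $W_2$ lies beyond another boundary plane of an adjacent hyperbolic piece, and we use \eqref{eq:formula}.

Fix a wall $W$, and write $B(R)$ for balls about the base-points. Theorem \ref{thm:KL} applies to every scaling sequence and every ultrafilter. Hence there are walls $W'_R$, of the same kind as $W$, such that within $B(R)$ each of $f(W)$ and $W'_R$ lies in the $o(R)$-neighbourhood of the other. By $(*)$, $W'_R=W'_{2R}$ for large $R$. So $f(W)$ is sublinearly close to a single wall $W'$. Using an inverse of $f$, we see that $W\mapsto W'$ is a bijection.

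Let $W,W_1,W_2$ be distinct walls, and suppose that $W$ does not lie between $W_1$ and $W_2$. Then $W_1$ and $W_2$ lie in a common half-space bounded by a plane $F\subset W$, in which $d(\cdot,W)=d(\cdot,F)$. For large $R$, use $(*)$ to choose $x_i\in W_i\cap B(R)$ at distance at least $\varepsilon R/2$ from $F$. Since $X$ is a Hadamard manifold and $F$ is totally geodesic, the normal exponential map identifies the half-space with $F\times[0,\infty)$. So $x_1$ and $x_2$ are joined, inside $B(CR)$, by a path that stays at distance at least $\varepsilon R/2$ from $W$.

Apply $f$ to a fine subdivision of this path, and interpolate by geodesics, which have length $o(R)$. Join the two ends to $W'_1$ and $W'_2$ by segments of length $o(R)$. For large $R$ the resulting path misses $W'$. So $W'$ does not lie between $W_1'$ and $W'_2$. By symmetry, the bijection preserves betweenness.

Call two walls adjacent if no wall lies between them. The maximal sets of pairwise adjacent walls are of two sorts. Some are pairs of Seifert pieces that share a plane. The others are infinite, and consist of all the walls that meet one hyperbolic piece. Thus the walls, their kinds and their betweenness determine the coloured tree.
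\end{proof}

\section{Geometric manifolds and connected sums}\label{sec:sums}

We now prove Theorem \ref{thm:B}. The number of ends is an SBE invariant \cite{Cor19}. By geometrization, a closed 3-manifold whose group has finitely many ends is either geometric, or irreducible and non-geometric.

The geometries $\HH^2\times\RR$ and $\widetilde{\mathrm{SL}}_2(\RR)$ are quasi-isometric. Apart from this, the geometries are distinguished by the biLipschitz types of their asymptotic cones; see \cite{Gro93,KL95}. These cones are a point ($S^3$), a line ($S^2\times\RR$), Euclidean space, the sub-Riemannian Heisenberg group (Nil), a branching real tree ($\HH^3$), the product of such a tree with a line ($\HH^2\times\RR$), and a space that is not simply connected (Sol). The cones of an irreducible non-geometric manifold are contractible, contain planes and have cut points \cite{KL95}, so they differ from all of these. Together with Theorem \ref{thm:A}, this settles the groups with finitely many ends.

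Suppose that $\pi_1M$ has infinitely many ends. Let $A_1,\dots,A_k$ be the groups of the aspherical prime summands of $M$. By Papasoglu and Whyte \cite{PW02}, $\pi_1M$ is quasi-isometric to $A_1*\dots*A_k*F_2$. Moreover, the quasi-isometry type of this free product does not change if a factor $A_i$ is repeated or is replaced by a quasi-isometric group. Theorem \ref{thm:B} is therefore a consequence of the following two lemmas.

\begin{lemma}
Let $A,A',B$ be finitely generated groups. If $A$ and $A'$ are non-amenable and $\theta$-SBE, then $A*B$ and $A'*B$ are $\theta$-SBE.
\end{lemma}

\begin{proof}
We first make a $\theta$-SBE $f\colon A\to A'$ bijective, in the spirit of \cite{Why99}. Since $A'$ is non-amenable, there are injections $s_0,s_1\colon A'\to A'$ with disjoint images, at bounded distance from the identity. Choose binary words $\mathsf w_1,\mathsf w_2,\dots$, none a prefix of another, with $\mathsf w_i$ of length $O(1+\log i)$. The corresponding compositions $s_{\mathsf w_i}$ of $s_0$ and $s_1$ have pairwise disjoint images.

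The fibre of $f$ through $x$ has diameter $O(\theta(\|x\|))$, so it has at most $e^{C\theta(\|x\|)}$ points. Number the points of each fibre, and send the $i$-th point $x$ to $s_{\mathsf w_i}(fx)$. This is an injection at distance $O(\theta)$ from $f$. Do the same for an inverse of $f$. The Schr\"oder--Bernstein construction gives a bijection that agrees at each point with the first injection or with the inverse of the second. It is at distance $O(\theta)$ from $f$. After a left translation it fixes the identity element.

Now apply this bijection to each $A$-letter of a reduced word in $A*B$. The length of each letter changes by a bounded factor. The distance between two reduced words is a sum of lengths of letters, plus at most one distance between two letters of the same factor. So the resulting bijection is a $\theta$-SBE.
\end{proof}

\begin{lemma}
Let $A_i$ and $A'_j$ be one-ended finitely presented groups. If $A_1*\dots*A_k*F_2$ and $A'_1*\dots*A'_l*F_2$ are SBE, then each $A_i$ is SBE to some $A'_j$.
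\end{lemma}

\begin{proof}
Let $f$ be the SBE and let $A=A_i$. Model the target as a tree of vertex spaces joined by separating edges, each vertex space being a point or a Cayley graph of some $A'_j$.

We use the following standard property of $A$. For $z\in A$ and large $\rho$, any two points of $B(z,R)\setminus B(z,C\rho)$ are joined by a path in $B(z,R+C)\setminus B(z,\rho)$. Indeed, each of them lies on a bi-infinite geodesic, so by one-endedness they are joined outside $B(z,2\rho)$. Finite presentation allows one to replace the parts of that path outside $B(z,R)$ by paths near the sphere of radius $R$.

Fix a large $R$, and let $e$ be a separating edge. The points of $A\cap B(10R)$ that are sent within $o(R)$ of $e$ form a set of diameter $o(R)$, uniformly in $e$. By the property above, $f(A\cap B(R))$ lies on one side of $e$, apart from points within $o(R)$ of $e$. Orient $e$ towards that side. Distant edges point towards the base-point, so following the arrows leads to a vertex space $Y_R$ with no outgoing edge. Then $f(A\cap B(R))$ lies within $o(R)$ of $Y_R$.

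This image has diameter at least $R/C$, and distinct vertex spaces are separated by an edge. So for large $R$ we have $Y_R=Y_{2R}$, and this space is not a point. Thus $f$ sends $A$ into a sublinear neighbourhood of a copy $Y$ of some $A'_j$. In the same way, an inverse of $f$ sends $Y$ into a sublinear neighbourhood of a vertex space of the source, which can only be $A$. Hence $A$ and $Y$ are SBE.
\end{proof}

\end{document}
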